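# Bounded Degree Flips and Fillings in Every Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider triangulations of PL manifolds in which every vertex has at most $k$ neighbors. We prove that any two such triangulations of a closed $d$-manifold are connected by bistellar flips during which all degrees stay below a constant $k'$ that depends only on $d$ and $k$. The passage from $k$ to $k'$ cannot be avoided: for $d\ge 6$, no computable function of $k$ bounds $k'$.

We also consider a problem of Manin and Weinberger: how large must a bounded degree ball be if its boundary is a prescribed bounded degree sphere? For spheres of dimension $7,15,23,\dots$ we raise the lower bound from quadratic to exponential. In every dimension we show that the size is bounded by a computable function.

## 1 Introduction

A bistellar flip finds part of the boundary of a $(d+1)$-simplex inside a triangulated $d$-manifold and exchanges it for the complementary part. On a surface this is an edge flip, or the insertion or deletion of a vertex of degree three. Pachner [19] proved that flips connect any two triangulations of a closed PL manifold. The number of flips has been bounded for the 3-sphere [16] and for geometric triangulations of manifolds of constant curvature [9]. These results do not keep the vertex degrees under control along the way.

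A bound on the degrees is the combinatorial counterpart of a bound on the curvature, and it excludes no manifold. Cooper and Thurston [5] triangulate all closed orientable 3-manifolds with five types of vertex links. Manin and Weinberger [15] note that in each dimension a single degree bound suffices for all PL manifolds. This leads to our first question: does Pachner's theorem hold within the world of bounded degree triangulations?

The only answer we know in the literature concerns convex polygons. Aichholzer et al. [1] show that the triangulations of degree at most $k$ are connected by edge flips for $k\geq 7$, and that $O(n\log n)$ flips suffice if degree $k+4$ is tolerated in between. Their idea is to replace fans by *zigzags*, which triangulate a polygon of any size with degree four, and then to merge and rotate zigzags without creating large degrees.

A zigzag is a bounded degree disk of linear size with a prescribed boundary. Our second question asks for its analogue in higher dimensions. Gromov [7] sketched why a bounded degree 2-sphere bounds a bounded degree ball of linear size. Manin and Weinberger [15] pose the problem for $d$-spheres with $d\ge3$, for which they report that no upper bound is available. They prove a quadratic lower bound for $d=8u-1$. If the filling may be any manifold, they show that size $O(n^{1+\varepsilon})$ is enough.

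**Results.** In Section 2 we answer the first question in every dimension. Any two triangulations of degree at most $k$ of a closed PL $d$-manifold are connected by flips through triangulations of degree at most $k'(d,k)$. The constant depends neither on the manifold nor on the number of simplices. For $d\ge6$ it is not bounded by any computable function of $k$. The proof uses bounded degree balls, which are higher-dimensional analogues of the zigzags of [1].

In Section 3 we turn to the second question. We prove an exponential lower bound for $d=8u-1$, which rules out any polynomial analogue of the zigzag, and a computable upper bound for all $d$. We do not determine the exact growth.

## 2 Flipping with relaxed degree bounds

**Definitions and notation.** A *triangulation* is a finite simplicial complex whose vertex links are PL spheres or PL balls. All balls and spheres are PL unless they are called smooth. The *degree* of a complex is the largest number of neighbors of a vertex. A subcomplex is *induced* if it contains every simplex whose vertices it contains. We write $\operatorname{sd}$ for barycentric subdivision and $*$ for the join.

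Suppose that a simplex $A$ has link $\partial B$, where the simplex $B$ is not in the triangulation. A *flip* replaces $A*\partial B$ by $\partial A*B$. For a closed PL $d$-manifold $M$, let $\mathcal F_k(M)$ be the graph whose nodes are the triangulations of $M$ of degree at most $k$, up to isomorphism, and whose edges are flips.

We use the following classical facts [14, 19, 20].

- **(P1)** Any two triangulations of a closed PL manifold are connected by flips.
- **(P2)** A triangulated ball can be turned into the cone over its boundary by flips that leave the boundary unchanged. See [3], or Theorem 3.6 and Section 5 of [14].
- **(P3)** Removing the interior of a $j$-ball from a $j$-sphere leaves a ball. A PL homeomorphism between the boundaries of two balls extends to the balls.

For a simplex $\sigma$ of a triangulation $R$, the *dual cell* $D(\sigma,R)$ is the subcomplex of $\operatorname{sd}R$ formed by the chains of simplices containing $\sigma$. The cells $D(\sigma,R)$ for $\sigma\in R$, together with $D(\sigma,\partial R)$ for $\sigma\in\partial R$, form a *cell structure* $R^*$. By this we mean a finite family of balls whose interiors partition the manifold, such that the boundary of each ball is a union of others. A point in the interior of a simplex $\rho$ lies only in cells dual to faces of $\rho$. Hence it lies in at most $2^{\dim R+2}$ cells of $R^*$, *however large the degree of $R$ is*.

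All complexes have dimension at most $d+1$. A quantity is *bounded* if it is at most a function of $d$ and of the bounds in the hypotheses. We write $T\approx T'$ if $T$ and $T'$ are connected by flips through triangulations of bounded degree. This relation may be chained any number of times, provided that the same bound works for all steps.

We begin by showing that the degree bound has to be relaxed. The use of unrecognizability to limit flip sequences goes back to Nabutovsky and Ben-Av [18].

**Theorem 1.** *Let $d\ge6$ and let $f$ be a computable function. For infinitely many $k$ there are two triangulations of $S^d$ of degree at most $k$ that are not connected in $\mathcal F_{f(k)}(S^d)$.*

*Proof.* Suppose that such triangulations are connected for all $k\ge k_0$. Let $L$ be a $(d-1)$-sphere with $m$ vertices, and put $k=\max(k_0,m+1)$. The suspension of $L$ has degree at most $k$, so it is connected to $\partial\Delta^{d+1}$ in $\mathcal F_{f(k)}(S^d)$.

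Follow one apex $v$ of the suspension until it is deleted or the sequence ends. At that moment its link is $\partial\Delta^d$. Each earlier flip either leaves the link of $v$ unchanged or changes it by a flip. Hence $L$ is connected to $\partial\Delta^d$ by flips through complexes with at most $f(k)$ vertices.

Conversely, any complex with this property is a sphere, and the property can be tested by a finite search. So $(d-1)$-spheres can be recognized by an algorithm. This contradicts Novikov's theorem [22], since $d-1\ge5$. ∎

The rest of this section proves that some relaxation always works.

**Theorem 2.** *For all $d$ and $k$ there is a $k'$ such that, for every closed PL $d$-manifold $M$, any two triangulations of $M$ of degree at most $k$ are connected in $\mathcal F_{k'}(M)$.*

**Proof outline.** On a surface, the dual cell of a vertex of large degree is a polygon that $\operatorname{sd}R$ triangulates as a fan. If we put a zigzag into every dual cell instead, we get a triangulation of bounded degree, whatever $R$ was. We take an arbitrary flip sequence and apply such a replacement to each of its members. The work lies in passing from one choice of zigzags to another.

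In Subsection 2.1 we show how to flip to any subdivision of bounded degree. Subsection 2.2 introduces *tame* homeomorphisms, which are those realized by such subdivisions. Subsection 2.3 contains the main step: a tame map between the boundaries of two balls extends to a tame map of the balls. This takes the place of rotating a zigzag. In Subsection 2.4 we construct the replacements and finish the proof.

### 2.1 Flipping to a subdivision

We use polyhedral complexes, whose cells are convex polytopes meeting face to face. Such a complex is *bounded* if every cell meets a bounded number of cells. For simplicial complexes this is equivalent to bounded degree. A subdivision $X'$ of $X$ is *small* if every cell of $X$ contains a bounded number of cells of $X'$.

The *overlay* $X\wedge Y$ consists of the intersections of a cell of $X$ with a cell of $Y$. If $\sigma\cap\tau$ meets $\sigma'\cap\tau'$, then $\sigma$ meets $\sigma'$ and $\tau$ meets $\tau'$. So the overlay of two bounded complexes is bounded.

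For a simplicial complex $T$, let $T^{(m)}$ be obtained by cutting every simplex along the hyperplanes on which a barycentric coordinate is a multiple of $2^{-m}$. Then $T^{(0)}=T$, each $T^{(m+1)}$ is a small subdivision of $T^{(m)}$, and the mesh tends to zero. If $T$ has bounded degree, then $T^{(m)}$ is bounded uniformly in $m$. Within each simplex, the cells of all $T^{(m)}$ have finitely many shapes up to translation and scaling.

**Lemma 1.** *Let $T$ be a simplicial complex of bounded degree and let $X$ be a bounded subdivision of $T$. There is a sequence of uniformly bounded subdivisions leading from $T$ to $X$ in which, of any two consecutive members, one is a small subdivision of the other.*

*Proof.* Every point has a neighborhood that meets only those cells of $X$ that contain the point. By compactness there is an $m$ such that each cell of $T^{(m)}$ meets a bounded number of cells of $X$. Then $X\wedge T^{(m)}$ is a small subdivision of $T^{(m)}$. The required sequence is
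$$T^{(0)},\ T^{(1)},\ \dots,\ T^{(m)},\ X\wedge T^{(m)},\ X\wedge T^{(m-1)},\ \dots,\ X\wedge T^{(0)}=X.\qquad∎$$

**Lemma 2.** *Let $T$ be a triangulation of bounded degree of a closed $d$-manifold, and let $T'$ be a simplicial subdivision of bounded degree. Then $T\approx T'$.*

*Proof.* Let $X$ be a bounded polyhedral complex on the manifold. Let $Y$ be a small simplicial subdivision in which every cell $\sigma$ of $X$ is triangulated by an induced subcomplex $Y|\sigma$. We claim that $Y\approx\operatorname{sd}X$.

The claim applies to $Y=\operatorname{sd}X'$ for every small subdivision $X'$ of $X$. It also applies to $Y=X$ if $X$ is simplicial. With Lemma 1 it therefore gives $T\approx\operatorname{sd}T\approx\operatorname{sd}T'\approx T'$.

To prove the claim, let $Y_p$ agree with $Y$ on the $p$-skeleton of $X$, and cone each higher cell $\rho$ from a new vertex $b_\rho$, in order of increasing dimension. Then $Y_d=Y$ and $Y_0=\operatorname{sd}X$. The simplices of $Y_p$ have the form
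$$\tau*b_{\rho_1}*\dots*b_{\rho_r},$$
where $\rho_1\subset\dots\subset\rho_r$ are cells of dimension greater than $p$, and $\tau$ is a possibly empty simplex of $Y$ in the $p$-skeleton and in $\rho_1$.

For a $p$-cell $\sigma$, let $L_\sigma$ be the sphere formed by the chains of cells that properly contain $\sigma$. Then $B_\sigma=(Y|\sigma)*L_\sigma$ is a $d$-ball with a bounded number of simplices. By the above description it is induced in $Y_p$. These balls have disjoint interiors, and replacing each of them by the cone over its boundary turns $Y_p$ into $Y_{p-1}$.

We make the replacements one at a time, using (P2). Each ball is still induced when its turn comes. A flip inside it therefore cannot create a simplex that already exists outside, so all flips are legal. There are finitely many types of balls $B_\sigma$, and we fix one flip sequence for each type. Every vertex lies in a bounded number of the balls, so the degrees stay bounded. ∎

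**Lemma 3.** *Let $T$ be a simplicial complex of bounded degree and let $T'$ be a simplicial subdivision of bounded degree. The prisms $\sigma\times[0,1]$, $\sigma\in T$, have a simplicial subdivision of bounded degree whose two ends are $T$ and $T'$. Both ends are induced.*

*Proof.* Place the complexes from Lemma 1 at distinct heights, using at least two heights. Between consecutive heights, use the prisms over the cells of the coarser complex. We obtain a decomposition into convex polytopes in which the boundary of each is a union of others, and each meets a bounded number of others. In order of increasing dimension, cone every polytope that does not lie in one of the two ends from an interior point. ∎

### 2.2 Tame homeomorphisms

Consider a finite family of convex polytopes, each contained in a simplex of a complex $T$. We call the family *sparse* if each member has a bounded number of faces and each point lies in a bounded number of members.

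**Lemma 4.** *Given a sparse family in a complex $T$ of bounded degree, there is a simplicial subdivision of $T$ of bounded degree in which all members are subcomplexes.*

*Proof.* As in Lemma 1, choose $m$ such that each cell $c$ of $T^{(m)}$ meets a bounded number of members. Assign to $c$ a bounded list of affine functions on $c$, such that the intersection of $c$ with any member is defined by sign conditions on these functions. Add to the list of $c$ the restrictions of the functions of all cells containing $c$. The lists remain bounded.

Partition the relative interior of each cell according to the signs of its functions. The pieces are relatively open convex polytopes. The boundary of each piece is a union of pieces, because the list of a face includes the restricted list of the cell. Coning the pieces in order of increasing dimension gives the subdivision. ∎

A homeomorphism between two complexes of bounded degree is *tame* if its domain is covered by a sparse family, each member of which is mapped affinely into a simplex. Inverses and restrictions to subcomplexes are tame. The composition of a bounded number of tame homeomorphisms is tame, as one sees by intersecting the members of the families.

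By Lemma 4, a tame homeomorphism is a simplicial isomorphism between subdivisions of bounded degree. Hence Lemma 2 gives the following.

**Corollary 1.** *If two triangulations $T$ and $T'$ of bounded degree of a closed manifold are tamely homeomorphic, then $T\approx T'$.*

**Lemma 5.** *Let $B$ be a triangulation of bounded degree. Let $B^+$ be obtained by attaching a collar $\partial B\times[0,1]$, triangulated as in Lemma 3, along $\partial B\times\{0\}$. There is a tame homeomorphism $B\to B^+$ that sends each $x\in\partial B$ to $(x,1)$.*

*Proof.* We match the cells of $B^*$ with cells in $B^+$. For $\sigma\notin\partial B$, the cell $D(\sigma,B)$ is matched with itself. For $\sigma\in\partial B$, we match
$$D(\sigma,\partial B)\ \text{ with }\ D(\sigma,\partial B)\times\{1\},\qquad D(\sigma,B)\ \text{ with }\ D(\sigma,B)\cup\bigl(D(\sigma,\partial B)\times[0,1]\bigr).$$
The last set is the union of two balls along a common boundary ball, and so it is a ball. The matching respects boundaries.

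All these cells are built from simplices and prisms in one of finitely many ways. For each way, fix a PL homeomorphism from the cell onto a simplex. Start with the prescribed map on $\partial B$, and extend it over the remaining cells in order of increasing dimension, by coning in these simplices. By induction, the map has a bounded number of affine pieces on each cell, each with a bounded number of faces. Thus it is tame. ∎

### 2.3 Extending over a ball

Coning does not give a tame map on a large ball, since too many pieces meet at the apex. We get around the apex by smoothing the ball.

A *smoothing* of a PL manifold is a smooth structure in which all simplices of some subdivision are smoothly embedded. Two smoothings are *concordant rel* a closed set $C$ if they are the ends of a smoothing of the product with an interval, and this smoothing is a product near $C$. We need three standard facts about PL manifolds without boundary, valid in all dimensions [8]; see also [12, Essays I and IV].

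- **(S1)** If two smoothings are concordant rel $C$, there is a diffeomorphism between them that is the identity near $C$.
- **(S2)** Let $\alpha$ be a smoothing, $U$ an open set, and $D\subset U$ a compact set. If $\alpha|U$ is concordant rel $C\cap U$ to $\gamma$, then $\alpha$ is concordant rel $C$ to a smoothing that equals $\gamma$ near $D$.
- **(S3)** Let $C$ be a closed subpolyhedron of $U$, where $(U,C)$ has the homotopy type of a finite CW pair. The smoothings of $U$ with a given germ along $C$ form finitely many concordance classes rel $C$.

Fact (S3) holds because these classes correspond to homotopy classes rel $C$ of sections of a fibration with fiber $PL/O$, and all homotopy groups of $PL/O$ are finite [4, 11].

For a vertex $v$ of a triangulation $X$, let $U_v$ be its open star and let $D_v=D(v,X)$. The sets $D_v$ are compact, satisfy $D_v\subset U_v$, and cover $X$. The *pattern* of a smoothing at $v$ is the star of $v$ together with the germ of the smoothing along $D_v$, up to simplicial isomorphism. The next lemma is a relative statement in the spirit of the bounded geometry smoothings of [15].

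**Lemma 6.** *For every $k$ and every finite list $\Lambda$ of patterns there is a finite list $\Lambda'$ with the following property. Let $X$ be a triangulation of degree at most $k$ of a closed manifold. Let $\alpha$ be a smoothing whose patterns at the vertices of a set $A$ belong to $\Lambda$. Then $\alpha$ is concordant rel $C=\bigcup_{w\in A}D_w$ to a smoothing all of whose patterns belong to $\Lambda'$.*

*Proof.* The vertices outside $A$ split into $k+1$ independent sets. It suffices to add one independent set $I$ to $A$ at the price of a longer finite list, and to do so $k+1$ times.

Let $v\in I$. The set $C\cap U_v$ is the union of the sets $D_w\cap U_v$ over the neighbors $w\in A$ of $v$. The germ of $\alpha$ along it is determined by the patterns at these neighbors and by the way their stars overlap the star of $v$. So there are finitely many possibilities for the star of $v$ together with this set and this germ.

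The pair $(U_v,C\cap U_v)$ arises from a finite simplicial pair by deleting a subcomplex, so (S3) applies. For each possibility, fix one smoothing of $U_v$ from each of the finitely many concordance classes rel $C\cap U_v$. Let $\gamma_v$ be the representative of the class of $\alpha|U_v$.

The sets $U_v$, $v\in I$, are disjoint. By (S2), $\alpha$ is concordant rel $C$ to a smoothing that equals $\gamma_v$ near $D_v$ for every $v\in I$. Its patterns at $I$ come from a finite list, and its patterns at $A$ are unchanged. ∎

For each pattern in $\Lambda'$ we fix a subdivision of $D_v$ into smoothly embedded simplices. Thus a smoothing produced by Lemma 6 comes with a sparse cover by smoothly embedded simplices.

To return from smooth maps to PL maps we use Whitehead's secant approximation [17, Sections 8 and 9]. Let $F$ be a map from a finite complex to $\mathbb R^j$ that is smooth on every simplex. Its *secant map* on a subdivision agrees with $F$ at the vertices and is affine on the simplices.

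- **(S4)** If the mesh of the subdivisions tends to zero and their simplices have finitely many shapes up to similarity, then the secant maps converge to $F$ in the $C^1$ sense. If $F$ is, on some subcomplex, the restriction of a smooth triangulation of $\mathbb R^j$, then the secant maps eventually embed this subcomplex.

**Lemma 7.** *Let $B$ and $B'$ be $j$-balls of bounded degree. Every tame homeomorphism $\partial B'\to\partial B$ extends to a tame homeomorphism $B'\to B$.*

*Proof.* Assume $j\ge1$. The given map identifies bounded degree subdivisions of the two boundaries. Call this common complex $S$. Attach to each ball a collar from Lemma 3 whose outer end is $S$. By Lemma 5, we may thus assume that $\partial B=\partial B'=S$, that $S$ is induced in both balls, and that the given map is the identity.

Attach one more collar $S\times[0,1]$, triangulated in the same way for both balls, to obtain balls $P$ and $P'$. By Lemma 5 again, it suffices to find a tame homeomorphism $P'\to P$ that is the identity on the boundary.

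*Smoothing the two balls.* Glue a copy $E$ of $B$ to the boundary of $P$, and likewise to the boundary of $P'$. This gives spheres $X=P\cup E$ and $X'=P'\cup E$ of bounded degree. By (P3), there is a PL homeomorphism $H\colon X'\to X$ that is the identity on $E$ and on the last collar. Let $A$ be the vertex set of $E$. The vertices of $A$ have the same stars in $X$ and in $X'$, and $C=\bigcup_{w\in A}D_w$ contains $E$.

The sphere $X$ has a smoothing diffeomorphic to the standard sphere. Apply Lemma 6 to it, with no vertices prescribed, and call the result $\beta$. By (S1), $X_\beta$ is still diffeomorphic to the standard sphere.

The smoothing $H^*\beta$ of $X'$ has the same patterns at $A$ as $\beta$. A second application of Lemma 6 gives a smoothing $\beta'$ that is concordant to $H^*\beta$ rel $C$ and has all its patterns in a fixed finite list. By (S1), there is a diffeomorphism $\Psi\colon X'_{\beta'}\to X_\beta$ that is the identity on $E$.

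*Making the maps piecewise linear.* Delete an interior point of $E$ from $X_\beta$, and let $\psi$ be a diffeomorphism from the remainder to $\mathbb R^j$. The embeddings $\psi|P$ and $\psi\Psi|P'$ agree on the boundary. Let $Y$ be the complex obtained by gluing $P$ and $P'$ along their boundaries only. The two embeddings define a map $F\colon Y\to\mathbb R^j$. By Lemma 4 and the remark after Lemma 6, $F$ is smooth on every simplex of a subdivision $Y_1$ of bounded degree.

Let $G$ be the secant map of $F$ on $\operatorname{sd}(Y_1^{(m)})$, with centroids as barycenters. By (S4), for large $m$ the map $G$ embeds each of $P$ and $P'$. The two images are $j$-balls in $\mathbb R^j$ with the same boundary, so they coincide. Therefore
$$h=(G|P)^{-1}\circ(G|P')$$
is a homeomorphism $P'\to P$ that is the identity on the boundary.

We have no control over $m$, and we need none, because the degree of $\operatorname{sd}(Y_1^{(m)})$ is bounded independently of $m$. The images of its simplices give two triangulations of bounded degree of the same ball in $\mathbb R^j$. Their overlay pulls back to a sparse cover of $P'$ on whose members $h$ is affine. Hence $h$ is tame. ∎

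### 2.4 Replacing cones by bounded degree balls

We can now construct the substitute for a zigzag.

**Lemma 8.** *Every $(j-1)$-sphere $S$ of bounded degree is the boundary of a $j$-ball of bounded degree in which $S$ is induced.*

*Proof.* For $j=1$ take a path with two edges. For $j\ge2$, identify one facet of $S$ with one facet of $\partial\Delta^j$. The complements of these facets are balls by (P3). By Lemma 7, the identification extends to a tame homeomorphism $S\to\partial\Delta^j$. So $S$ and $\partial\Delta^j$ have isomorphic subdivisions $S'$ of bounded degree. Using Lemma 3, attach to $\Delta^j$ a collar leading from $\partial\Delta^j$ to $S'$, and then a collar leading from $S'$ to $S$. ∎

A *model* of a cell structure on a compact PL manifold $M$ is a triangulation $T$ of bounded degree, together with a PL homeomorphism $M\to T$ that maps every cell onto a subcomplex. The construction in part (a) below follows a strategy of Gromov [7], as described in [15]. It reproves the existence of bounded degree triangulations, which we do not claim as new.

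**Lemma 9.** *Consider a cell structure in which every point lies in a bounded number of cells.*

*(a) It has a model. If a union of cells is already triangulated with bounded degree, with these cells as subcomplexes, then the model can be chosen to extend this triangulation.*

*(b) Any two models are tamely homeomorphic.*

*Proof.* Both parts go by induction on the dimension $j$ of the cells.

For (a), the boundary of a $j$-cell that is not yet triangulated is already a sphere of bounded degree. Fill it with the ball from Lemma 8, and extend the PL homeomorphism by (P3). The result is a simplicial complex, since the sphere is induced in the new ball. Each vertex lies in a bounded number of cells, so the degree remains bounded.

For (b), suppose that we have a tame homeomorphism between the $(j-1)$-skeleta that respects the cells. Extend it over each $j$-cell by Lemma 7. The union of the sparse covers is sparse, again because each point lies in a bounded number of cells.

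In both parts the bounds grow only once per dimension. ∎

*Proof of Theorem 2.* Let $T$ and $T'$ have degree at most $k$. By (P1) there is a flip sequence $T=R_0,R_1,\dots,R_s=T'$, in which the degrees may be arbitrarily large. We may assume $s\ge1$.

The flip from $R_i$ to $R_{i+1}$ replaces a ball $K$ by a ball $K'$ with the same boundary. Both balls have at most $d+2$ vertices. Let $N$ be the common remainder of the two triangulations. By (P3), applied to links, $N$ is a triangulated manifold with boundary $\partial K$.

By Lemma 9(a), the cell structure $N^*$ has a model $Z$ that restricts to $\operatorname{sd}\partial K$ on the boundary. Put
$$Q_i^+=Z\cup\operatorname{sd}K,\qquad Q_{i+1}^-=Z\cup\operatorname{sd}K'.$$
The degrees of these triangulations are bounded in terms of $d$ alone. Every cell of $R_i^*$ has the form $D(\sigma,N)\cup D(\sigma,K)$, where one of the two parts may be empty. Hence $Q_i^+$ is a model of $R_i^*$. Likewise, $Q_{i+1}^-$ is a model of $R_{i+1}^*$. By Lemma 7, the identity of $Z$ extends to a tame homeomorphism $Q_i^+\to Q_{i+1}^-$.

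Put $Q_0^-=\operatorname{sd}T$ and $Q_s^+=\operatorname{sd}T'$. These are models of $R_0^*$ and $R_s^*$, with degrees bounded in terms of $d$ and $k$. For every $i$, the two models $Q_i^-$ and $Q_i^+$ of $R_i^*$ are tamely homeomorphic by Lemma 9(b). Lemma 2 and Corollary 1 now give
$$T\approx Q_0^-\approx Q_0^+\approx Q_1^-\approx\dots\approx Q_s^-\approx Q_s^+\approx T'.$$
At every step the bound depends only on $d$ and $k$. ∎

## 3 The size of bounded degree balls

Lemma 8 says nothing about the number of simplices in the ball. We first show that this number can be exponential. As in [15], the obstruction is a Pontryagin number. The new ingredient is a tridiagonal unimodular matrix with bounded entries whose inverse has an exponentially large entry.

We use the PL Poincaré theorem, which says that a closed PL manifold of dimension at least five that is a homotopy sphere is a PL sphere [11, 20]. We also use the existence of local formulas [6, 13]. Each rational Pontryagin number of a closed oriented triangulation is a sum, over the vertices, of a number that depends only on the oriented link. For bounded degree there are finitely many links. So the Pontryagin number is then at most a constant times the number of facets.

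**Theorem 3.** *Let $d=8u-1$ with $u\ge1$. There are constants $k$ and $c>0$ such that the following holds for every $k'$ and all sufficiently large $n$. There is a $d$-sphere $S$ of degree at most $k$ with at most $n$ facets such that every ball of degree at most $k'$ with boundary $S$ has at least $2^{cn}$ facets.*

*Proof.* Let $q=4u$. Oriented vector bundles of rank $q$ over $S^q$ form the group $\pi_q(BSO(q))$. The Euler number $e$ and the value of the Pontryagin class $p_u$ on $S^q$ are homomorphisms on this group. The tangent bundle $\tau$ has $e=2$ and $p_u=0$.

The group maps onto $\pi_q(BSO)\cong\mathbb Z$, on which $p_u$ is nonzero. So some bundle $\eta$ has $p_u\neq0$. We use the three bundles
$$\xi_+=2\tau,\qquad \xi_-=-2\tau,\qquad \xi_0=2\eta-e(\eta)\tau .$$
Their Euler numbers are $4$, $-4$ and $0$. The class $p_u$ vanishes on $\xi_\pm$ and takes an integer value $\lambda\ne0$ on $\xi_0$.

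For $r\ge2$, plumb their disk bundles along a path: first $r$ copies of $\xi_+$, then $\xi_0$, then $r-1$ copies of $\xi_-$. Call the resulting $(d+1)$-manifold $W_r$. The zero sections form a basis of $H_q(W_r)$. In this basis the intersection matrix $\Omega$ is tridiagonal, with off-diagonal entries $1$ and diagonal
$$(\underbrace{4,\dots,4}_{r},\,0,\,\underbrace{-4,\dots,-4}_{r-1}).$$

Let $a_0=1$, $a_1=4$ and $a_i=4a_{i-1}-a_{i-2}$. Then $a_i\ge3^i$ and $a_{i-1}^2-a_ia_{i-2}=1$. A block of $i$ consecutive entries $4$ has determinant $a_i$, and a block of $i$ consecutive entries $-4$ has determinant $(-1)^ia_i$. Expanding along row $r+1$ and applying Cramer's rule gives
$$\det\Omega=(-1)^r\,(a_{r-1}^2-a_ra_{r-2})=\pm1,\qquad \bigl|(\Omega^{-1})_{r+1,r+1}\bigr|=a_ra_{r-1}\ge3^{2r-1}.$$
A plumbing along a tree with $q\geq 3$ and unimodular matrix is bounded by a homotopy sphere [2, Chapter V]. Hence $\partial W_r$ is a PL sphere.

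To triangulate $W_r$, regard the three disk bundles as PL bundles with fiber a cube $I^q$. In each of them fix two disjoint plumbing regions $I^q\times I^q$. Triangulate the three total spaces once, so that all six regions are subcomplexes with the same triangulation, symmetric under exchanging the factors. Glue copies of these pieces and subdivide barycentrically twice. Then $W_r$ has $O(r)$ facets, its degree $k$ is independent of $r$, and its boundary $S_r$ is induced.

Now let $B$ be a ball of degree at most $k'$ with boundary $S_r$. The closed manifold $M=W_r\cup B$ has degree at most $k+k'$ and intersection matrix $\Omega$. The class $p_u(M)$ takes the value $\lambda$ on the zero section of $\xi_0$ and vanishes on the other zero sections. By Poincaré duality,
$$\bigl|p_u^2[M]\bigr|=\lambda^2\,\bigl|(\Omega^{-1})_{r+1,r+1}\bigr|\ge3^{2r-1}.$$
By the local formula, $B$ has at least $3^{2r-1}/C-O(r)$ facets, where $C$ depends only on $d$ and $k+k'$. Choosing $r$ proportional to $n$ proves the theorem. ∎

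Coning off $\partial W_r$ gives a closed $8u$-manifold with $O(r)$ facets and the same Pontryagin number. So even if we may change the triangulation freely, reaching a fixed degree bound can force an exponential increase in size.

Spheres cannot be recognized in high dimensions, and in view of Theorem 1 one might expect the size of the balls to outgrow every computable function as well. This is not the case.

**Theorem 4.** *For all $d$ and $k$ there are a constant $k'$ and a computable function $f$ such that every $d$-sphere of degree at most $k$ with $n$ facets bounds a ball of degree at most $k'$ with at most $f(n)$ facets.*

*Proof.* Let $W$ be any compact PL $(d+1)$-manifold whose boundary carries a triangulation $S$ of degree at most $k$. Extend $S$ to a triangulation $R$ of $W$. By Lemma 9(a), $R^*$ has a model with boundary $\operatorname{sd}S$. Attach a collar from $\operatorname{sd}S$ to $S$ by Lemma 3. This triangulates $W$ with boundary $S$ and degree at most some $k'=k'(d,k)$.

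There are finitely many spheres and balls with at most $\max(k,k')$ vertices. We build their list into our algorithm. It can then decide whether a complex of degree at most $\max(k,k')$ is a PL manifold.

Let $d\ge4$. Given $n$, list all closed triangulations of dimension $d$ and degree at most $k$ that have $n$ facets and the homology of a sphere. By a theorem of Kervaire [10], each of them bounds a contractible PL manifold. By the first paragraph, this manifold can be triangulated with degree at most $k'$ and the given boundary. Contractibility has a finite certificate, consisting of a homology computation and a proof that the fundamental group is trivial. So an exhaustive search finds such a filling for every member of the list. Let $f(n)$ be the largest number of facets among the fillings found.

If a member $S$ of the list is a sphere, then its filling together with the cone over $S$ is a homotopy sphere of dimension at least five. By the Poincaré theorem and (P3), the filling is a ball.

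For $d\le3$ the spheres themselves can be listed, since they can be recognized [21]. For each of them we search for a filling of degree at most $k'$, together with a flip sequence from its union with the cone over the boundary to $\partial\Delta^{d+2}$. Such a pair exists by the first paragraph and (P1), and the filling is a ball by (P3). ∎

## 4 Conclusions and future work

We showed that Pachner's theorem survives a bound on the vertex degrees, once the bound is relaxed by an amount that depends only on the dimension and on the original bound. Together with Lemma 9(a), this gives in each dimension two finite lists of vertex links. The first suffices to triangulate every closed PL manifold, and the second suffices to connect any two such triangulations of the same manifold by flips.

For $d\ge6$ the relaxation is not computably bounded. For $d\le5$ we do not know how small it can be. In particular, it is open whether $\mathcal F_k(M)$ itself is connected for 3-manifolds and large $k$, as it is for convex polygons [1]. Our proof gives no bound on the length of the flip sequences.

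For balls with a prescribed boundary, a wide gap remains between Theorems 3 and 4. An explicit upper bound seems to require a quantitative version of the surgery behind Kervaire's theorem. The obstruction in Theorem 3 exists only for $d\equiv3\pmod4$, so polynomial size may still be possible in the other dimensions.
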